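\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{bigtheo}{Theorem}
\renewcommand{\thebigtheo}{\Alph{bigtheo}}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{obs}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}

\title{\textbf{The splitting of multiple limit cycles\\ and the structural stability of quadratic vector fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sotomayor (1985) and Shafer (1987) asked whether a planar polynomial vector field of degree $n$ with a non-hyperbolic limit cycle of odd multiplicity is always structurally unstable under polynomial perturbations of degree $n$. This is the missing step in the characterization of the structurally stable polynomial vector fields. We answer the question affirmatively for $n=2$, the lowest degree in which limit cycles exist. Our main result (Theorem~A) shows that, at any limit cycle of multiplicity at least three of a quadratic vector field, the first two Taylor coefficients of the displacement map are independent functions of the coefficients of the vector field. Hence every multiple limit cycle splits under a quadratic perturbation, and every triple one unfolds versally inside the quadratic family. As a consequence (Theorem~B), a quadratic vector field is structurally stable among the quadratic ones if and only if its Poincar\'e compactification has only hyperbolic singular points and periodic orbits, and no saddle connections off the equator. The limit cycle is not assumed to be small, algebraic or close to an integrable system. The proof bounds the number of sign changes of the kernel that represents the variation of the multiplier. It rests on a monotonicity property of the integral of the divergence along certain arcs, which we derive from the convexity of the periodic orbits of quadratic systems.
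\end{abstract}

\tableofcontents

\section{Introduction and main results}

A periodic orbit $\gamma$ of a planar analytic differential system
\[
\dot x=P(x,y),\qquad \dot y=Q(x,y),
\]
is a \emph{limit cycle} if no other periodic orbit lies in some neighbourhood of it. Let us identify the system with the vector field $X=P\partial_x+Q\partial_y$ and take an analytic transverse section parametrized by $s$, with $s=0$ on $\gamma$. Any vector field $Y$ close to $X$ has a return map $\Pi(s;Y)$ on this section, and its periodic orbits near $\gamma$ correspond to the zeros of the \emph{displacement map} $\delta(s;Y):=\Pi(s;Y)-s$. The \emph{multiplicity} of the limit cycle is the order $\ell$ of the zero of $\delta(\,\cdot\,;X)$ at $s=0$. The cycle is \emph{hyperbolic} if $\ell=1$ and \emph{multiple} otherwise. It is semi-stable precisely when $\ell$ is even.

A multiple limit cycle can be split into several ones by a small smooth perturbation, see \cite{ALGM}. For this reason the hyperbolicity of the periodic orbits is one of the conditions in the classical criterion for structural stability due to Andronov and Pontryagin \cite{AP} and Peixoto \cite{Peixoto}. The situation changes if we work in the space $\XX_n$ of polynomial vector fields of degree at most $n$, with the topology of the coefficients. Only finitely many independent perturbations are then available, and the limit cycle is in general a transcendental curve about which nothing explicit is known.

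Structural stability in $\XX_n$ was studied by Sotomayor \cite{Soto} and Shafer \cite{Shafer}. The first author requires the Poincar\'e compactification $\hat X$ on the sphere to be stable, by means of equivalences that preserve the equator. The second one works in the plane. Both notions imply the following one.

\begin{defi}\label{weak}
A vector field $X\in\XX_n$ is \emph{weakly structurally stable} if for every $Y$ in a neighbourhood of $X$ in $\XX_n$ there is a homeomorphism of $\R^2$ that sends the orbits of $X$ to those of $Y$, preserving the sense of all of them or reversing the sense of all of them.
\end{defi}

Let us recall the result of Sotomayor in the quadratic case, see \cite{Soto} and also the account in \cite[\S 1]{GS}. For $X\in\XX_2$ consider the conditions:
\begin{enumerate}[(S1)]
\item $\hat X$ has finitely many singular points and all of them are hyperbolic.
\item $X$ has finitely many periodic orbits and all of them are hyperbolic.
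\item $\hat X$ has no saddle connections outside the equator.
\end{enumerate}

\begin{theo}[Sotomayor]\label{soto}
The structurally stable vector fields are dense in $\XX_2$. If $X$ satisfies {\rm (S1)}, {\rm (S2)} and {\rm (S3)} then it is structurally stable. Conversely, if $X$ is structurally stable then it satisfies {\rm (S1)} and {\rm (S3)}, and it has finitely many periodic orbits, none of them of even multiplicity.
\end{theo}

The same gap between the necessary and the sufficient conditions appears in every degree and in both approaches. It led to the following problem, see \cite[Problem 1.1]{Soto} and \cite[Question 3.4]{Shafer}.

\begin{question}
Must a vector field $X\in\XX_n$ with a multiple limit cycle of odd multiplicity be structurally unstable in $\XX_n$?
\end{question}

The Question is listed as open in the recent papers \cite{BBS,GS}, and to our knowledge it has not been answered for any $n\geqslant 2$. The closest previous results are the following:
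\begin{itemize}
\item Rotating the vector field does not increase its degree and, by the theory of Duff \cite{Duff}, it splits or destroys any limit cycle of even multiplicity. A limit cycle of odd multiplicity simply persists. Gasull and Santana \cite{GS} use this to show that the Hilbert numbers are realized by structurally stable vector fields with only hyperbolic limit cycles.
\item Santana \cite{Santana} proves the instability of the multiple limit cycles of odd multiplicity when the polynomial vector fields are given Whitney's topology. This does not cover the perturbation of the coefficients in a fixed degree.
\item Art\'es, Kooij and Llibre \cite{AKL} classify the phase portraits of the structurally stable quadratic vector fields modulo limit cycles.
\item Perko \cite{Perko95} describes the cusp bifurcation surfaces of triple limit cycles in analytic families, assuming a non-degeneracy condition on the displacement map. Triple limit cycles do occur in $\XX_2$, for instance in Bautin's unfolding of a weak focus of order three \cite{Bautin}.
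\end{itemize}
Our main result shows that in $\XX_2$ the non-degeneracy condition always holds.

\begin{bigtheo}\label{A}
Let $\gamma$ be a limit cycle of multiplicity $\ell\geqslant 2$ of a vector field $X\in\XX_2$. Then the following holds:
\begin{enumerate}[$(a)$]
\item If $\ell\geqslant 3$ then the map $Y\mapsto\big(\delta(0;Y),\partial_s\delta(0;Y)\big)$, from a neighbourhood of $X$ in $\XX_2$ to $\R^2$, is a submersion at $X$.
\item Given any neighbourhood of $\gamma$, there are vector fields in $\XX_2$ arbitrarily close to $X$ with at least two hyperbolic limit cycles in it, and with at least three if $\ell$ is odd.
\item If $\ell=3$ then, near $(0,X)\in\R\times\XX_2$,
\[
\delta(s;Y)=\eta(s;Y)\big(\bar s^{\,3}+\beta_1(Y)\bar s+\beta_0(Y)\big)\quad\text{with }\bar s=s-\beta_2(Y),
\]
where all the functions are analytic, $\eta$ does not vanish, $\beta_i(X)=0$, and $d\beta_0$ and $d\beta_1$ are linearly independent at $X$. In particular, the vector fields close to $X$ with a triple limit cycle close to $\gamma$ form an analytic submanifold of $\XX_2$ of codimension two.
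\end{enumerate}
\end{bigtheo}

This answers the Question for $n=2$ and closes the gap in Theorem~\ref{soto}.

\begin{bigtheo}\label{B}
The following holds for any $X\in\XX_2$:
\begin{enumerate}[$(a)$]
\item If $X$ is weakly structurally stable, in particular if it is structurally stable in the sense of Sotomayor or Shafer, then all its periodic orbits are hyperbolic.
\item $X$ is structurally stable in the sense of Sotomayor if and only if it satisfies {\rm (S1)}, {\rm (S2)} and {\rm (S3)}.
\end{enumerate}
\end{bigtheo}

Some comments about these results and their proofs are in order:
\begin{itemize}
\item The perturbations are very simple. In suitable affine coordinates, the two independent directions in $(a)$ of Theorem~\ref{A} are $P\partial_y$ and $\rho(x)\partial_y$, where $\rho$ is a polynomial of degree at most two. We locate the roots of $\rho$ at the sign changes of a function defined along $\gamma$, and most of the work consists in showing that there are at most two of them.
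\item We use two classical facts about quadratic systems: the convexity of their periodic orbits, see \cite{Coppel}, and their reduction to Li\'enard form, which goes back to Cherkas, see \cite{Coppel2}. Comparing integrals of the divergence along nested arcs is also classical, as in the uniqueness theorem of Zhang Zhifen \cite{Zhang}. Here the comparison is made along the rays from a suitable interior point, so that no hypothesis on the Li\'enard functions is needed. We do not use any bound for the number or the multiplicity of the limit cycles.
\item The convexity fails in higher degree, and we do not settle the Question for $n\geqslant 3$.
\end{itemize}

In Section~\ref{sec2} we introduce the Li\'enard coordinates and compute the first variation of the displacement map. Section~\ref{sec3} contains the monotonicity property of the integral of the divergence (Proposition~\ref{key}) and its consequences for a limit cycle of multiplicity at least three. In Section~\ref{sec4} we bound the number of sign changes, and in Section~\ref{sec5} we prove Theorems~\ref{A} and~\ref{B}. An inequality needed for Proposition~\ref{key} is proved in Appendix~\ref{app}.

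\section{Li\'enard form and variation of the displacement map}\label{sec2}

Throughout the paper $\gamma$ is a limit cycle of $X=P\partial_x+Q\partial_y\in\XX_2$ and $\Omega$ is the open region that it encloses. This region contains a singular point and it is convex, see \cite{Coppel}.

\subsection{The normal form}\label{sec21}

Given a point $O=(x_O,y_O)\in\Omega$ we define
\[
R_O(x,y):=(y-y_O)P(x,y)-(x-x_O)Q(x,y).
\]
In polar coordinates $(r,\vartheta)$ centered at $O$ we have $\dot\vartheta=-R_O/r^2$. By convexity, every ray from $O$ meets $\gamma$ once and transversally. Hence $R_O$ does not vanish on $\gamma$, and it is positive there if $\gamma$ turns clockwise.

\begin{obs}\label{chord}
Fix a unit vector $\omega$ and write $R_O(O+r\omega)=r\psi(r)$. Then $\psi$ is the component of $X$ normal to the line $O+\R\omega$, a polynomial in $r$ of degree at most two. This line meets $\gamma$ at $r=r_+>0$ and $r=-r_-<0$, where $\psi$ takes values of opposite signs. Therefore $\psi$ has exactly one zero in $[-r_-,r_+]$, and it is simple. If $\gamma$ turns clockwise then $\psi(r_+)>0>\psi(-r_-)$.
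\end{obs}

\begin{lem}\label{normal}
There are affine coordinates in which the origin belongs to $\Omega$ and
\begin{equation}\label{nf}
P=(1+bx)y+cx^2,\qquad Q=q_1x+q_2y+q_3x^2+q_4xy+ay^2.
\end{equation}
In any such coordinates, if $[x_-,x_+]$ is the projection of $\gamma$ to the $x$-axis, the following holds:
\begin{enumerate}[$(a)$]
\item $p(x):=1+bx$ is positive on $[x_-,x_+]$. The graph of $y_0(x):=-cx^2/p(x)$ lies in $\Omega$ for $x\in(x_-,x_+)$ and meets $\gamma$ for $x=x_\pm$. Moreover $\gamma$ turns clockwise.
\item The polynomial
\[
\RR(m,x):=\frac{mP(x,mx)-Q(x,mx)}{x}=m^2-q_2m-q_1+x\big((b-a)m^2+(c-q_4)m-q_3\big)
\]
is positive whenever $(x,mx)\in\overline\Omega$. In particular $\RR(m,0)>0$ for all $m\in\R$.
\end{enumerate}
\end{lem}

\begin{proof}
We place at the origin a singular point in $\Omega$. By Remark~\ref{chord} with $O=(0,0)$ we have $\psi'(0)\neq0$ for every $\omega$, so the linear part of $X$ has no real eigenvectors. If $P_2$ and $Q_2$ are the quadratic parts of $P$ and $Q$, the cubic form $xQ_2-yP_2$ vanishes on some line through the origin. Taking this line as $\{x=0\}$ removes the monomial $y^2$ from $P$. Since $(0,1)$ is not an eigenvector, $\partial_yP(0,0)\neq0$. We can thus take the linear part of $P$ as the new coordinate $y$, which gives \eqref{nf}.

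For $x\in(x_-,x_+)$ the function $y\mapsto P(x,y)=p(x)y+cx^2$ has opposite signs at the ends of the vertical chord of $\gamma$. Hence $p(x)\neq0$ and $(x,y_0(x))\in\Omega$. At a point of $\gamma$ with $x=x_\pm$ we have $P=0$. If $p(x_\pm)=0$ then the line $\{x=x_\pm\}$ would be invariant, which is impossible because it meets $\gamma$. Thus $p>0$ on $[x_-,x_+]$ and that point is $(x_\pm,y_0(x_\pm))$. Since $P>0$ above the graph of $y_0$, the cycle turns clockwise. This proves $(a)$.

For $O=(0,0)$ and $\omega=(1,m)/\sqrt{1+m^2}$ we have $\psi=x\RR(m,x)/\sqrt{1+m^2}$. By Remark~\ref{chord} its only zero on the chord is a simple zero at $x=0$, and it is positive at the right end. This gives $(b)$.
\end{proof}

On the strip $\{p>0\}$, which contains $\overline\Omega$, we define
\[
E(x):=\exp\Big(-\int_0^x\frac{a\,d\xi}{p(\xi)}\Big),\qquad u:=\int_0^x\frac{E(\xi)}{p(\xi)}\,d\xi,\qquad v:=E(x)\big(y-y_0(x)\big).
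\]
Since $\dot x=p\,(y-y_0)$ and $\partial_xP(x,y_0)=-p\,\frac{dy_0}{dx}$, in the coordinates $(u,v)$ the system becomes
\begin{equation}\label{lienard}
\dot u=v,\qquad \dot v=-g+fv,
\end{equation}
where
\begin{equation}\label{fg}
f=(\partial_xP+\partial_yQ)(x,y_0)=q_2+(2c+q_4)x+(b+2a)y_0(x),\qquad g=-E\,Q(x,y_0)=xE\,\Gamma.
\end{equation}
Here $\Gamma(x):=\RR(m_0(x),x)$ and $m_0(x):=-cx/p(x)$, so that $y_0=xm_0$. By Lemma~\ref{normal}, $\Gamma$ is positive on $[x_-,x_+]$. Thus $g$ has the sign of $x$, which is the sign of $u$.

We regard $f$ and $g$ as functions of either $x$ or $u$, and we write $u_\pm$, $u_1$, \dots\ for the values of $u$ at $x_\pm$, $x_1$, \dots\ From now on a prime denotes the derivative with respect to $u$, whereas the convexity of $f$ always refers to the variable $x$. Since $\frac{d^2y_0}{dx^2}=-2c/p^3$, the function $f$ is either convex or concave.

Note that $\oint_\gamma\varphi(x)v\,dt=\oint_\gamma\varphi\,du=0$ for any continuous function $\varphi$ of $x$. Integrating $\frac{d}{dt}\frac{v^2}{2}=-gv+fv^2$ along $\gamma$ we therefore get
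\begin{equation}\label{mean}
\oint_\gamma fv^2\,dt=0.
\end{equation}

\begin{lem}\label{cases}
Reversing the time if necessary, the coordinates in Lemma~\ref{normal} can be chosen so that $f$ is convex, there is $x_1\in(x_-,x_+)$ with $f>0$ on $[x_-,x_1)$, and one of the following holds:
\begin{enumerate}[\rm (I)]
\item $f<0$ on $(x_1,x_+)$.
\item There is $x_2\in(x_1,x_+)$ such that $f<0$ on $(x_1,x_2)$ and $f>0$ on $(x_2,x_+]$.
\end{enumerate}
\end{lem}

\begin{proof}
If $f\equiv0$ then \eqref{lienard} is Hamiltonian and has no limit cycles. Hence, by \eqref{mean}, $f$ takes both signs on $(x_-,x_+)$. The changes $(x,y,t)\mapsto(x,-y,-t)$ and $(x,y)\mapsto(-x,-y)$ preserve the form \eqref{nf}, and they replace $f(x)$ by $-f(x)$ and $f(-x)$, respectively. With the first one we make $f$ convex. Then $f$ is negative on a proper open subinterval of $(x_-,x_+)$ and positive outside its closure. With the second one we ensure that the left end of this subinterval is not $x_-$.
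\end{proof}

\subsection{The first variation}\label{sec22}

From here to the end of Section~\ref{sec4} we assume that $\gamma$ has multiplicity $\ell\geqslant3$, and we use the coordinates given by Lemma~\ref{cases}.

\begin{obs}\label{indep}
Assertion $(a)$ in Theorem~\ref{A} does not depend on the section, on its parametrization or on the direction of time. Indeed, any other displacement map has the form $\eta(s;Y)\,\delta(\tau(s;Y);Y)$, where $\eta$ does not vanish and $\tau(\,\cdot\,;Y)$ is a local diffeomorphism with $\tau(0;X)=0$. As $\delta(s;X)=O(s^3)$, the differentials at $X$ of the first two Taylor coefficients change by an invertible triangular matrix.
\end{obs}

The assumption $\ell\geqslant3$ allows us to treat the orbits near $\gamma$ as if they were closed, up to an error that does not affect our computations.

\begin{defi}\label{adapted}
A pair $(H,V)$ of analytic functions in a neighbourhood of $\gamma$ is \emph{adapted} if $H$ vanishes on $\gamma$ and is positive outside it, $dH\neq0$, $V>0$ and
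\[
X=\bar X+O(H^3),\quad\text{where }\bar X:=V\big(\partial_vH\,\partial_u-\partial_uH\,\partial_v\big).
\]
We then denote by $\gamma_h$ the periodic orbit $\{H=h\}$ of $\bar X$, so that $\gamma_0=\gamma$.
\end{defi}

In the coordinates $(u,v)$ we have $\dv X=f$ and $\dv\bar X=\bar X\log V$. Hence any adapted pair satisfies
\begin{equation}\label{HV}
XH=O(H^3),\qquad V\partial_vH=v+O(H^3),\qquad \bar X\log V=f+O(H^2).
\end{equation}

\begin{lem}\label{exist}
Adapted pairs exist. If $(H,V)$ is adapted then so is $\big(H+\lambda H^2,V/(1+2\lambda H)\big)$ for any $\lambda\in\R$.
\end{lem}

\begin{proof}
Take analytic coordinates $(\tau,\zeta)\in\R/\mathbb Z\times(-\varepsilon,\varepsilon)$ near $\gamma=\{\zeta=0\}$, with $X\tau>0$ and $\zeta>0$ outside $\gamma$. On the universal covering, let $S(\tau,\zeta)$ be the value of $\zeta$ at which the orbit through $(\tau,\zeta)$ meets $\{\tau=0\}$. Then $XS=0$ and, since $\ell\geqslant3$, $S(\tau+1,\zeta)=S(\tau,\zeta)+O(\zeta^3)$. The Taylor polynomial $H$ of degree two of $S$ with respect to $\zeta$ is therefore periodic in $\tau$. As $X\zeta=O(\zeta)$, it satisfies $XH=X(H-S)=O(H^3)$.

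The vector $N:=(g-fv,v)$ is orthogonal to $X$ in the $(u,v)$-plane, and along $\gamma$ it points outwards. Hence $\nabla H=N/V+(XH)X/|X|^2$ for a positive analytic function $V$, and $(H,V)$ is adapted. The second assertion is clear because that substitution does not change $\bar X$.
\end{proof}

\begin{lem}\label{melnikov}
Let $(H,V)$ be adapted and parametrize the transverse section by $h=H$. If $G$ is analytic near $\gamma$ then
\[
\partial_\varepsilon\delta(h;X+\varepsilon G\partial_v)\big|_{\varepsilon=0}=M_0(G)+M_1(G)\,h+O(h^2),
\]
where
\[
M_0(G):=\oint_\gamma\frac{Gv}{V}\,dt\quad\text{and}\quad M_1(G):=\oint_\gamma\big(\partial_vG-G\,\partial_v\log V\big)\,dt.
\]
The substitution in Lemma~\ref{exist} preserves $M_0(G)$ and replaces $M_1(G)$ by $M_1(G)+2\lambda M_0(G)$.
\end{lem}

\begin{proof}
The displacement is the integral of $XH+\varepsilon G\,\partial_vH$ along one turn of the perturbed orbit, on which $H=O(|h|+|\varepsilon|)$. By \eqref{HV}, the first summand contributes an analytic function of $(h,\varepsilon)$ of order at least three. Its derivative with respect to $\varepsilon$ at $\varepsilon=0$ is thus $O(h^2)$. The derivative of the second contribution is the integral of $G\,\partial_vH\,dt$ along one turn of the orbit of $X$. This differs by $O(h^3)$ from the same integral along the orbit $\gamma_h$ of $\bar X$, which is
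\[
M(h):=\oint_{\gamma_h}\frac{G}{V}\,du.
\]
Clearly $M(0)=M_0(G)$. Since the curves turn clockwise, Green's formula shows that $M(h)-M(0)$ is the integral of $\partial_v(G/V)\,du\,dv$ over $\{0<H<h\}$ for $h>0$. On $\gamma$ we have $|\nabla H|=|X|/V$, so the coarea formula gives
\[
\frac{dM}{dh}(0)=\oint_\gamma V\,\partial_v(G/V)\,dt=M_1(G).
\]
Finally, the substitution does not change $V$ on $\gamma$, and it adds $-2\lambda\,\partial_vH=-2\lambda v/V$ to $\partial_v\log V$ there.
\end{proof}

\section{Monotonicity of the integral of the divergence}\label{sec3}

In this section and the next one $(H,V)$ is any adapted pair. Over $(u_-,u_+)$ the limit cycle consists of two analytic arcs, $v=v_+(u)>0$ and $v=v_-(u)<0$. Let $V_\pm(u)$ and $\theta_\pm(u)$ be the restrictions to these arcs of $V$ and of
\[
\theta:=\frac{\partial_vV}{v},
\]
respectively. We omit the subscript in the formulas that hold on both arcs. Our aim is to determine the sign of
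\[
W:=\theta_+-\theta_-,
\]
which measures how the integral of the divergence along the part of $\gamma_h$ to the left of a vertical line varies with $h$.

\begin{lem}\label{odes}
Let $v=v_\pm(u,h)$ be the arcs of $\gamma_h$. Then $\theta_\pm(u)=\partial_h\log V(u,v_\pm(u,h))|_{h=0}$, and on both arcs of $\gamma$
\begin{equation}\label{ode1}
v'=f-\frac gv,\qquad V'=\frac{fV}{v},\qquad \theta'=-\frac{fV}{v^3}.
\end{equation}
Consequently
\begin{equation}\label{ode2}
\Big(\frac{V}{|v|}\Big)'=\frac{gV}{|v|^3},\qquad \Big(\theta-\frac{V}{v^2}\Big)'=-\frac{2gV}{v^4},\qquad W'=-f\Big(\frac{V_+}{v_+^3}+\frac{V_-}{|v_-|^3}\Big).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{HV}, $\partial_hv_\pm(u,0)=1/\partial_vH=V/v$, which gives the first assertion. Also by \eqref{HV},
\[
\partial_u\big[\log V(u,v_\pm(u,h))\big]=\frac{f(u)}{v_\pm(u,h)}+O(h^2)
\]
locally uniformly in $u$. The terms of order zero and one in $h$ give the equations for $V$ and $\theta$. The equation for $v$ is \eqref{lienard}, and \eqref{ode2} follows from \eqref{ode1}.
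\end{proof}

\begin{lem}\label{sigma}
Set $\sigma:=v_++v_-$ and $\Lambda(u):=\exp\big(-\int_0^u\frac{g}{v_+|v_-|}\,du\big)$. Then
\[
\sigma'=2f+\frac{g\,\sigma}{v_+|v_-|}\quad\text{and}\quad \sigma(u)\Lambda(u)=2\int_{u_-}^uf\Lambda\,du=-2\int_u^{u_+}f\Lambda\,du.
\]
In particular, in case {\rm (I)} we have $v_+>|v_-|$ on $(u_-,u_+)$.
\end{lem}

\begin{proof}
The first equality follows from \eqref{ode1}, and it implies $(\sigma\Lambda)'=2f\Lambda$. Since $g$ has the sign of $u$, we have $0<\Lambda\leqslant1$, so $\sigma\Lambda$ tends to zero as $u\to u_\pm$. This gives the integral formulas. In case (I) the first one shows that $\sigma>0$ on $(u_-,u_1]$ and the second one that $\sigma>0$ on $[u_1,u_+)$.
\end{proof}

The next result is the only step in the study of $W$ that uses the geometry of quadratic systems.

\begin{prop}\label{key}
In both cases {\rm (I)} and {\rm (II)} we have $W(u_*)>0$, where $u_*:=\min(u_1,0)$.
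\end{prop}

\begin{proof}
Set $x_*:=\min(x_1,0)$ and $O:=(x_*,y_0(x_*))\in\Omega$, and take polar coordinates $(r,\vartheta)$ centered at $O$ in the $(x,y)$-plane. For small $h$ the curve $\gamma_h$ is a graph $r=r(\vartheta,h)$ with $\partial_hr>0$. Its arc in $\{x\leqslant x_*\}$ runs from the lower point $\vartheta=3\pi/2$ to the upper point $\vartheta=\pi/2$. Since $X\vartheta=-R_O/r^2$, from \eqref{HV} we get
\[
\log V(u_*,v_+(u_*,h))-\log V(u_*,v_-(u_*,h))=\int_{\pi/2}^{3\pi/2}\frac{f\,r^2}{R_O}\Big|_{r=r(\vartheta,h)}d\vartheta+O(h^2).
\]
By Lemma~\ref{odes}, $W(u_*)$ is the derivative of the left hand side at $h=0$. It therefore suffices to show that
\begin{equation}\label{radial}
\partial_r\Big(\frac{f\,r^2}{R_O}\Big)>0\quad\text{at every point of $\gamma$ with $x<x_*$.}
\end{equation}
We distinguish two cases.

\begin{enumerate}[1.]
\item Suppose that $x_1\leqslant0$, so that $x_*=x_1$. Fix $\omega=(\cos\vartheta,\sin\vartheta)$ with $\cos\vartheta<0$ and, following Remark~\ref{chord}, write $\psi(r)=\psi_0+\psi_1r+\psi_2r^2$. Since $P(O)=0$ and $Q(O)=-x_1\Gamma(x_1)\geqslant0$, we have $\psi_0=-Q(O)\cos\vartheta\geqslant0$. Moreover
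\[
0<r_-^2\psi(r_+)-r_+^2\psi(-r_-)=(r_++r_-)\big(\psi_0(r_--r_+)+\psi_1r_+r_-\big),
\]
so $\psi_0+\psi_1r_+>\psi_0r_+/r_-\geqslant0$. Hence, at $r=r_+$,
\[
\partial_r\Big(\frac{r^2}{\psi}\Big)=\frac{r(2\psi_0+\psi_1r)}{\psi^2}>0.
\]
On the other hand, $f(x_1+r\cos\vartheta)/r$ is positive and non-decreasing in $r$, because $f$ is convex and vanishes at $x_1$. Since $fr^2/R_O=(f/r)(r^2/\psi)$, this proves \eqref{radial}.

\item Suppose that $x_1>0$, so that $O$ is the origin. On the ray of slope $m=\tan\vartheta$ we have $R_O=x^2\RR(m,x)$, and so
\[
\frac{f\,r^2}{R_O}=(1+m^2)\,\frac{f(x)}{x_1-x}\cdot\frac{x_1-x}{\RR(m,x)}.
\]
By convexity, $f(x)/(x_1-x)$ is positive and non-increasing on $[x_-,x_1)$. The last factor is positive at the points of $\gamma$ with $x<0$ and, $\RR$ being affine in $x$,
\[
\partial_x\Big(\frac{x_1-x}{\RR(m,x)}\Big)=-\frac{\RR(m,x_1)}{\RR(m,x)^2}.
\]
This is negative by Proposition~\ref{tech}. Since $x$ decreases along the ray, \eqref{radial} follows.\qedhere
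\end{enumerate}
\end{proof}

\begin{prop}\label{one}
Case {\rm (II)} does not occur, and $W(0)>0$.
\end{prop}

\begin{proof}
Assume that we are in case (II). The change $(x,y)\mapsto(-x,-y)$ preserves this case and acts as $(u,v)\mapsto(-u,-v)$. It interchanges the two arcs, so it replaces $W(u)$ by $-W(-u)$. Hence we can suppose that $u_2\geqslant0$, and Proposition~\ref{key} applied after this change gives
\begin{equation}\label{Wneg}
W(u_2)<0.
\end{equation}
If $u_1\leqslant0$ then $W(u_1)>0$ by Proposition~\ref{key}, and $W$ increases on $[u_1,u_2]$ by \eqref{ode2}. This contradicts \eqref{Wneg}.

Suppose then that $u_1>0$, so that $W(0)>0$. We shall use repeatedly the following fact. If a continuous function $\varphi$ has the sign of $f$ on $[0,u_2]$, and $w$ is positive and non-decreasing there, then
\begin{equation}\label{weight}
\int_0^{u_2}\varphi\,du<0\quad\Longrightarrow\quad\int_0^{u_2}\varphi\,w\,du\leqslant w(u_1)\int_0^{u_2}\varphi\,du<0.
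\end{equation}
Since $f>0$ on $(u_-,0)$ and on $(u_2,u_+)$, Lemma~\ref{sigma} gives $\sigma(0)>0>\sigma(u_2)$, and hence $\int_0^{u_2}f\Lambda\,du<0$. As $1/\Lambda$ increases for $u>0$, \eqref{weight} yields $\int_0^{u_2}f\,du<0$.

Fix one of the two arcs and set $j:=V_\pm/|v_\pm|$. By \eqref{ode2} this function increases for $u>0$, so $\int_0^{u_2}fj\,du<0$. By \eqref{ode1} we have $V_\pm'=\pm fj$, and therefore
\[
\int_0^{u_2}\frac{fj}{V_\pm^2}\,du=\pm\frac{V_\pm(u_2)-V_\pm(0)}{V_\pm(0)V_\pm(u_2)}=\frac{1}{V_\pm(0)V_\pm(u_2)}\int_0^{u_2}fj\,du<0.
\]
Applying \eqref{weight} once more, now with $w=j^2$, we obtain $\int_0^{u_2}fV_\pm/|v_\pm|^3\,du<0$. This holds for both arcs, so \eqref{ode2} shows that $W(u_2)>W(0)>0$. This again contradicts \eqref{Wneg}.

We are thus in case (I). If $u_1\geqslant0$ then $W(0)>0$ by Proposition~\ref{key}. If $u_1<0$ then $W(u_1)>0$, and $W$ increases on $[u_1,0]$ by \eqref{ode2}.
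\end{proof}

\section{Sign changes of the kernel}\label{sec4}

By Proposition~\ref{one} we know that $f>0$ on $(u_-,u_1)$ and $f<0$ on $(u_1,u_+)$. We define
\[
k_\pm:=\frac{\theta_\pm}{V_\pm}\quad\text{and}\quad C:=k_--k_+.
\]
Since $\partial_v\log V\,dt=k\,du$ on both arcs, if $G$ depends only on $u$ then Lemma~\ref{melnikov} gives
\begin{equation}\label{kernel}
M_1(G)=\int_{u_-}^{u_+}G\,C\,du.
\end{equation}
In this section we bound the number of sign changes of $C$. From \eqref{ode1} we get
\begin{equation}\label{odek}
k'=-\frac{f\,(1+kv^2)}{v^3},
\end{equation}
and we begin by studying the sign of $1+kv^2$ on the upper arc.

\begin{lem}\label{strip}
If $\theta_+(0)>0$ then $k_+v_+^2>-1$ on $(u_-,u_+)$.
\end{lem}

\begin{proof}
We shall only use \eqref{ode1}, Lemma~\ref{sigma} and the signs of $f$ and $g$. All of them are preserved if we replace $v_\pm$, $V_\pm$, $\theta_\pm$, $f$ and $g$ by $v_\pm(-u)$, $V_\pm(-u)$, $\theta_\pm(-u)$, $-f(-u)$ and $-g(-u)$. We can thus assume that $u_1\geqslant0$. By \eqref{ode1} and \eqref{odek}, the function $\kappa:=k_+v_+^2$ satisfies
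\begin{equation}\label{kappa}
\kappa'=-\frac{f}{v_+}(1-\kappa)-\frac{2g}{v_+^2}\,\kappa.
\end{equation}
Note that $\kappa$ has the sign of $\theta_+$, which decreases on $(u_-,u_1]$. In particular $\kappa>0$ on $(u_-,0]$.

Let us consider next the interval $[0,u_1]$, assuming that $u_1>0$. We claim that
\begin{equation}\label{log2}
\int_0^{u_1}\frac{f}{v_+}\,du<\log2.
\end{equation}
To see this, set $F(u):=\int_0^uf\,du$. On $[0,u_1]$ we have $|v_-|'=-f-g/|v_-|\leqslant-f$, so $|v_-(u)|>F(u_1)-F(u)$. By Lemma~\ref{sigma} we also have $\sigma>0$ and $\sigma'\geqslant2f$ there, so $\sigma(u)>2F(u)$. Adding both inequalities gives $v_+(u)>F(u_1)+F(u)$. The integral in \eqref{log2} is therefore smaller than $\int_0^{u_1}F'/(F(u_1)+F)\,du=\log 2$, as claimed.

Suppose now that $\kappa(\bar u)<0$ for some $\bar u\in(0,u_1]$. Then $\kappa$ vanishes at some $u_0\in(0,\bar u)$ and is negative on $(u_0,\bar u]$. On this interval \eqref{kappa} gives $(\log(1-\kappa))'\leqslant f/v_+$, and so $1-\kappa(\bar u)<2$ by \eqref{log2}. This shows that $\kappa>-1$ on $(u_-,u_1]$.

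Finally, on $(u_1,u_+)$ we have $f<0<g$. By \eqref{kappa}, $\kappa'>0$ at any point of this interval where $\kappa=-1$. Hence $\kappa$ cannot reach the value $-1$ from above.
\end{proof}

\begin{prop}\label{two}
If $\theta_+(0)>0$ then $C$ has finitely many zeros in $(u_-,u_+)$ and changes sign at most twice.
\end{prop}

\begin{proof}
By \eqref{odek},
\[
C'=fB\quad\text{with}\quad B:=\frac{1+k_+v_+^2}{v_+^3}+\frac{1+k_-v_-^2}{|v_-|^3}.
\]
At a zero of $C$ we have $k_-=k_+$. Since $1+k_+v_+^2>0$ by Lemma~\ref{strip} and $v_-^2<v_+^2$ by Lemma~\ref{sigma}, it follows that $1+k_-v_-^2>0$ as well. Thus $B>0$ at every zero of $C$. Consequently $C'>0$ at each zero in $(u_-,u_1)$ and $C'<0$ at each zero in $(u_1,u_+)$, so each of these two intervals contains at most one zero. If $C(u_1)=0$ then $C'$ has the sign of $f$ near $u_1$. In that case $C$ has a strict local maximum at $u_1$ and does not change sign there.
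\end{proof}

\section{Proof of Theorems~\ref{A} and~\ref{B}}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{A}]
Let us prove $(a)$ first. By Remark~\ref{indep} we can use the coordinates of Lemma~\ref{cases} and parametrize the section by an adapted function $H$. The vector fields $P\partial_y$ and $\rho(x)\partial_y$, where $\rho$ is any polynomial of degree at most two, belong to $\XX_2$. In the coordinates $(u,v)$ they are $pv\,\partial_v$ and $E\rho\,\partial_v$, respectively. Since
\[
M_0(pv)=\oint_\gamma\frac{pv^2}{V}\,dt>0,
\]
by Lemmas~\ref{exist} and~\ref{melnikov} we can choose the adapted pair so that
\[
M_1(pv)=\oint_\gamma p\,\big(1-v\,\partial_v\log V\big)\,dt=0.
\]
The integrand is positive where $v=0$, so it must be negative somewhere. As $v\,\partial_v\log V=\theta v^2/V$, this means that $\theta-V/v^2$ is positive at some point of one of the two arcs. By \eqref{ode2}, on each arc this function attains its maximum at $u=0$. Hence $\theta_+(0)>0$ or $\theta_-(0)>0$. Since $\theta_+(0)>\theta_-(0)$ by Proposition~\ref{one}, in either case $\theta_+(0)>0$.

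We can therefore apply Proposition~\ref{two}. It provides a nonzero polynomial $\rho(x)$ of degree at most two such that $\rho\,C\geqslant0$ on $(u_-,u_+)$, with only finitely many zeros. Then $M_1(E\rho)>0$ by \eqref{kernel}. By Lemma~\ref{melnikov}, the Jacobian matrix of $(\delta,\partial_s\delta)|_{s=0}$ in the family $X+\varepsilon_0P\partial_y+\varepsilon_1\rho(x)\partial_y$, at $\varepsilon_0=\varepsilon_1=0$, is
\[
\begin{pmatrix}M_0(pv)&M_0(E\rho)\\0&M_1(E\rho)\end{pmatrix}.
\]
This matrix is invertible, which proves $(a)$.

To prove $(b)$, denote by $Y_\alpha\in\XX_2$ the vector field obtained by rotating the vectors of $Y$ through an angle $\alpha$. The classical formula for the variation of the displacement map, see \cite[Lemma 2]{Perko92} or \cite[\S 2]{GS}, expresses $\partial_\alpha\delta(0;X_\alpha)|_{\alpha=0}$ as a nonzero multiple of
\[
\oint_\gamma e^{-\int_0^t(\partial_xP+\partial_yQ)}\,(P^2+Q^2)\,dt.
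\]
So we can fix $s_0>0$, as small as we like, such that $s=0$ is the only zero of $\delta(\,\cdot\,;X)$ in $[-s_0,s_0]$ and $\partial_\alpha\delta(s;Y_\alpha)\neq0$ for $|s|\leqslant s_0$, $\alpha$ small and $Y$ close to $X$.

If $\ell$ is even then $\delta(\pm s_0;X)$ have the same sign, and a small rotation $Y$ of $X$ gives $\delta(0;Y)$ the opposite one. Thus $\delta(\,\cdot\,;Y)$ changes sign at least twice. If $\ell$ is odd we can suppose that $\delta(-s_0;X)<0<\delta(s_0;X)$, the other case being analogous. By $(a)$ there are vector fields $Y$ arbitrarily close to $X$ with $\delta(0;Y)=0$ and $\partial_s\delta(0;Y)<0$. Then $\delta(\,\cdot\,;Y)$ changes sign at least three times in $[-s_0,s_0]$. In both cases the sign changes persist for $Y_\alpha$ with $\alpha$ small. The set $\{\delta(s;Y_\alpha)=0\}$ is locally the graph of an analytic function $\alpha(s)$, whose critical points are the multiple zeros. By Sard's theorem there are arbitrarily small values of $\alpha$ for which all the zeros are simple. This proves $(b)$.

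Finally, if $\ell=3$, the expression in $(c)$ follows from the Weierstrass Preparation Theorem after a translation in $s$. At $Y=X$ the differentials of $\delta(0;Y)$ and $\partial_s\delta(0;Y)$ are
\[
\eta(0;X)\,d\beta_0\quad\text{and}\quad\eta(0;X)\,d\beta_1+\partial_s\eta(0;X)\,d\beta_0,
\]
respectively. Hence $d\beta_0$ and $d\beta_1$ are linearly independent by $(a)$. The vector fields with a triple limit cycle close to $\gamma$ are those in $\{\beta_0=\beta_1=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $X\in\XX_2$ be weakly structurally stable. By Theorem~\ref{soto}, it is equivalent in the sense of Definition~\ref{weak} to a vector field with finitely many periodic orbits, none of them semi-stable. Hence $X$ has a finite number $N$ of periodic orbits, and all of them are limit cycles of odd multiplicity. Take pairwise disjoint annular neighbourhoods of them. Since the displacement maps change sign, any vector field close enough to $X$ has a periodic orbit in each neighbourhood.

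If one of the limit cycles were not hyperbolic then, by $(b)$ in Theorem~\ref{A}, there would be vector fields in $\XX_2$ arbitrarily close to $X$ with at least $N+2$ periodic orbits. They cannot be equivalent to $X$, and this contradiction proves $(a)$. Assertion $(b)$ follows from $(a)$ and Theorem~\ref{soto}.
\end{proof}

\appendix

\section{A technical result for the proof of Proposition~\ref{key}}\label{app}

By Lemma~\ref{normal}, $\RR(m,x_1)$ is positive if $(x_1,mx_1)\in\overline\Omega$. Here we show that it is positive for every slope. We only use the results of Section~\ref{sec21}.

\begin{prop}\label{tech}
In the coordinates of Lemma~\ref{cases}, if $x_1>0$ then $\RR(m,x_1)>0$ for all $m\in\R$.
\end{prop}

\begin{proof}
Recall that $\RR$ is affine in $x$ and that $\RR(m,0)>0$. Hence
\begin{equation}\label{affine}
\RR(m,\xi)>0\text{ for some $\xi>0$}\quad\Longrightarrow\quad\RR(m,x)>0\text{ for all $x\in[0,\xi]$.}
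\end{equation}
Set $\alpha(x):=1+(b-a)x$ and $\mu:=m-m_0(x)$. Using $p\,m_0=-cx$ and \eqref{fg}, one checks that $\partial_m\RR(m_0,x)=-(m_0+f)$. Thus
\begin{equation}\label{Rmu}
\RR(m,x)=\alpha\mu^2-(m_0+f)\mu+\Gamma.
\end{equation}
Let us define
\[
A:=\oint_\gamma v^2\,dt\quad\text{and}\quad\bar x:=\frac1A\oint_\gamma x\,v^2\,dt\in(x_-,x_+).
\]
By \eqref{mean} and Jensen's inequality, $f(\bar x)\leqslant0$. Therefore $0<x_1\leqslant\bar x<x_+$.

Write $R$ for the function $R_O$ with $O=(0,0)$, which is positive on $\gamma$. We claim that
\begin{equation}\label{vertex}
A\,\partial_m\RR(m,\bar x)=\oint_\gamma\big(m-m_0(x)\big)E^2R\,dt\quad\text{for all $m\in\R$.}
\end{equation}
To prove it we fix $m$ and set $z:=xE(x)$, so that $g=\Gamma z$. Since $\dot x=pv/E$ and $\frac{dm_0}{dx}=-c/p^2$, we have $\dot z=\alpha v$ and $z\dot\mu=-m_0v$. Hence
\[
\frac{d}{dt}(\mu zv)=(\alpha\mu-m_0)v^2-\mu\Gamma z^2+\mu zf\,v.
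\]
The last summand has the form $\varphi(x)v$, so its integral along $\gamma$ vanishes. Thus $\oint_\gamma(\alpha\mu-m_0)v^2\,dt=\oint_\gamma\mu\Gamma z^2\,dt$. Combining this with \eqref{mean}, \eqref{Rmu} and the fact that $\partial_m\RR$ is affine in $x$, we get
\[
A\,\partial_m\RR(m,\bar x)=\oint_\gamma(2\alpha\mu-m_0-f)\,v^2\,dt=\oint_\gamma\mu\,(\alpha v^2+\Gamma z^2)\,dt.
\]
On the other hand, $R(x,y)=x^2\RR(y/x,x)$ and \eqref{Rmu} give $E^2R=\alpha v^2-(m_0+f)zv+\Gamma z^2$. After multiplying by $\mu$, the middle term again has the form $\varphi(x)v$. This proves the claim.

Comparing the coefficients of $m$ in \eqref{vertex} shows that $\alpha(\bar x)>0$. Since $\alpha$ is affine and $\alpha(0)=1$, we also have $\alpha(x_1)>0$.

Assume that $c\leqslant0$, so that $m_0$ is non-decreasing and $m_0(x_1)\geqslant0$. We consider three ranges of slopes.
\begin{enumerate}[1.]
\item If $m\leqslant m_0(x_1)$ then, at $x=x_1$, we have $\mu\leqslant0$, $f=0$ and $\alpha>0$. Hence \eqref{Rmu} gives $\RR(m,x_1)\geqslant\Gamma(x_1)>0$.
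\item If $m_0(x_1)\leqslant m\leqslant m_0(x_+)$ then $m=m_0(\xi)$ for some $\xi\in[x_1,x_+]$. Thus $\RR(m,\xi)=\Gamma(\xi)>0$, and $\RR(m,x_1)>0$ by \eqref{affine}.
\item Suppose that $m\geqslant m_0(x_+)$. By \eqref{vertex}, $\RR(\,\cdot\,,\bar x)$ is non-decreasing on $[m_0(x_+),+\infty)$. Moreover $\RR(m_0(x_+),\bar x)>0$ by \eqref{affine} with $\xi=x_+$. Hence $\RR(m,\bar x)>0$, and $\RR(m,x_1)>0$ by \eqref{affine} with $\xi=\bar x$.
\end{enumerate}
If $c>0$ then $m_0$ is decreasing and $m_0(x_1)<0$. The same three arguments apply to the ranges $m\geqslant m_0(x_1)$, $m_0(x_+)\leqslant m\leqslant m_0(x_1)$ and $m\leqslant m_0(x_+)$, respectively. In the last one, \eqref{vertex} shows that $\RR(\,\cdot\,,\bar x)$ is non-increasing on $(-\infty,m_0(x_+)]$.
\end{proof}

\end{document}
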